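\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,fullpage,amsthm}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\ind}{\mathbf{1}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\begin{document}
\title{Critical exponents for a model with coalescence, evaporation and deposition in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Massive particles diffuse and coalesce on $\Z^d$, while monomers are deposited at rate $q$ and evaporate at rate $p$. The expected stationary mass becomes infinite when $q$ passes a critical value $q_c$. We prove that for every $d\geq3$ and every $p>0$ this transition has the exponents predicted by mean field theory. At $q_c$ the mass distribution has tail $Am^{-3/2}$. Just below $q_c$ the tail is $Am^{-3/2}e^{-m/K}$, with $K$ of order $(q_c-q)^{-1}$. Just above $q_c$ the mass flux is of order $(q-q_c)^2$. From the empty state, the critical tail extends at time $t$ to masses of order $t^{2/3}$. We also show that the mean field tail is false in $d=1$.
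\end{abstract}

\section{Introduction}\label{s1}
Section \ref{s1.1} recalls the model, states the results on its critical behaviour and outlines the proof. Section \ref{s1.2} compares them with earlier predictions and theorems.

\subsection{Summary of results}\label{s1.1}
\noindent\textbf{Particle rules.} Each site $x\in\Z^d$ carries a mass $M_t(x)\in\{0,1,2,\ldots\}$. The following events occur independently at each site.

\textit{Coalescence.} At rate one the whole mass jumps to a uniformly chosen neighbour and is added to the mass there.

\textit{Deposition.} At rate $q$ the mass increases by one.

\textit{Evaporation.} At rate $p$ the mass decreases by one, unless it is zero.

\smallskip
Fix $p>0$. Connaughton, Rajesh, Tribe and Zaboronski \cite{CRTZ} showed that there is a unique stationary distribution. Write $M$ for the stationary mass at the origin and $m_k=m_k(q)=E[M^k]$. They also showed that
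\[
q_c=\sup\{q:m_1(q)<\infty\}
\]
is positive and finite. The order parameter is the flux $J(q)=q-pP[M>0]$, the rate per site at which mass is deposited and never evaporates. Majumdar, Krishnamurthy and Barma \cite{MKB1,MKB2} proposed the scaling laws
\[
P[M_t(0)=m]\approx m^{-\tau_c}\,\mathcal Y\big(m|q-q_c|^{\phi},\,m/t^{\alpha}\big),\qquad J(q)\approx(q-q_c)^{\theta},
\]
and found $\tau_c=5/2$, $\phi=1$, $\theta=2$, $\alpha=2/3$ in the mean field approximation. Our main result establishes all four values, the mass distribution being described through its tail. We write $f\asymp g$ when $f/g$ is bounded above and below by positive constants.

\begin{Theorem}\label{t1}
Let $d\geq3$ and $p>0$. There is a constant $A\in(0,\infty)$ such that the following hold.
\begin{enumerate}
\item[(i)] At $q=q_c$, $P[M>m]\sim Am^{-3/2}$ as $m\to\infty$.
\item[(ii)] As $q\uparrow q_c$,
\[
m_1(q_c)-m_1(q)\asymp(q_c-q)^{1/2},\qquad m_2(q)\asymp(q_c-q)^{-1/2}.
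\]
Put $K=m_2(q)^2/(4\pi A^2)\asymp(q_c-q)^{-1}$. If $q\uparrow q_c$ and $m\to\infty$ with $m/K$ bounded, then
\[
P[M>m]\sim A\,m^{-3/2}e^{-m/K}.
\]
\item[(iii)] As $q\downarrow q_c$, $J(q)\asymp(q-q_c)^2$.
\item[(iv)] Start the process with $q=q_c$ from the empty configuration, and let $m,t\to\infty$. Then $m^{3/2}P[M_t(0)>m]$ tends to $A$ if $m/t^{2/3}\to0$, and to $0$ if $m/t^{2/3}\to\infty$.
\end{enumerate}
\end{Theorem}

The moment equations of the model do not close. The main step is to show that a closed equation nevertheless holds at large masses. Let $\kappa$ be the probability that simple random walk never returns to its starting point, and put
\[
v(\lambda)=\int_0^\infty(1-e^{-\lambda m})P[M>m]\,dm=\lambda^{-1}E\big[e^{-\lambda M}-1+\lambda M\big].
\]

\begin{Theorem}\label{t2}
Let $d\geq3$. There are $c,C>0$ and, for each $q\in[q_c/2,q_c]$, numbers $\beta(q)\geq0$ and $B(q)\in[c,C]$ such that
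\[
\big|\kappa v(\lambda)^2+\beta v(\lambda)-B\lambda\big|\leq C\lambda^{1+c}\qquad\text{for }0<\lambda\leq1.
\]
Moreover $\beta(q)=0$ exactly when $q=q_c$.
\end{Theorem}

In one dimension the conclusion of Theorem \ref{t1}(i) fails.

\begin{Theorem}\label{t3}
Let $d=1$ and $q=q_c$. Then $E[M^r]=\infty$ for every $r>1$.
\end{Theorem}

Together these results confirm the prediction that the upper critical dimension is two. We make no claim about $d=2$ itself, where logarithmic corrections are expected, or about the values of the exponents in $d=1$.

The difficulty in the proof is a cancellation. A heavy particle gains mass at a rate of order one by sweeping up light particles, and loses it at a rate of order one by evaporation. Its net drift depends on correlations of all orders among the light particles, and we cannot compute it. Yet the exponent $3/2$ is decided by terms of relative size $m^{-1/2}$.

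We therefore define $-\beta$ as the drift along a tagged path, leave it unknown, and prove that actual heavy particles have the same drift to the required accuracy. The tool is a sum rule. Correlations are negative and variances are not, so the total depletion around a heavy particle is limited. In $d\geq3$ the particle feels only a small part of this depletion. Section \ref{s2} develops these facts. Section \ref{s3} deduces the mean field equation for test functions supported on large masses, and solves it. Section \ref{s4} finds the dependence on $q$ by following one added monomer.

\subsection{Background and related work}\label{s1.2}
The mean field exponents come from \cite{MKB1,MKB2}, where simulations in $d=1$ gave $\tau_c\approx1.83$. Rajesh \cite{Rajesh} argued that the upper critical dimension is two and that $\tau_c=11/6$ in $d=1$. He also observed that in mean field theory the third moment grows linearly in time at criticality. The constant $B$ in Theorem \ref{t2} plays the role of this flux of third moment. Further scaling predictions appear in \cite{CRZ}.

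The rigorous study began with \cite{CRTZ}, which proves negative association, bounds on $q_c$ and estimates for small and large $p$. Behaviour at criticality is listed there as open. That paper also asks whether $q_c$ is the point at which $J$ becomes positive, which for $d\geq3$ follows from Theorem \ref{t1}(iii). We know of no published proof of a critical exponent for this model in any dimension $d\geq1$.

The model is a parking process on the trees formed by coalescing random walks. On critical Galton--Watson trees, parking can be analysed exactly, because the subtrees are independent. Curien and H\'enard \cite{CH} located the transition there by differentiating in the arrival rate and following an extra car, an idea that we use in Section \ref{s4}. The exponent $5/2$, and the $3/2$-stable process that lies behind our time scale, are known in that setting \cite{CC1,CC2}. On $\Z^d$ the subtrees compete for space, and there is no exact recursion.

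Negative correlation for coalescing walks goes back to Arratia \cite{Arratia}. Van den Berg and Kesten \cite{BK} combined it with a variance bound to justify a rate equation for the particle density, and our sum rule develops their idea. We pass from pair covariances to general Lipschitz functions as in Newman \cite{Newman}.

\section{The tagged particle}\label{s2}
Section \ref{s2.1} collects the correlation inequalities. Section \ref{s2.2} defines the drift, shows that it vanishes at $q_c$, and proves Theorem \ref{t3}. Section \ref{s2.3} bounds the fluctuations about the drift. Constants $c,C$ depend only on $p$, $d$ and any indicated parameters. We write $\|\cdot\|_j$ for the $L^j$ norm and $e$ for a neighbour of the origin.

\subsection{Tools}\label{s2.1}
\noindent\textbf{Trees.} Place on $\Z^d\times\R$ independent Poisson processes of arrows from each site to each neighbour (rate $1/2d$), deposition marks (rate $q$) and evaporation marks (rate $p$). From each space-time point a forward path follows the arrows. We write $y\to x$ if the path from $(y,0)$ is at $x$ at the time under discussion.

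The \emph{tree} of $(x,t)$ is the set of points whose paths pass through $(x,t)$, with their marks. The number $N_S=N_S(x)$ of its points at time $t-S$ is the size of a voter model cluster. Until it dies, it jumps by $+1$ and by $-1$ at equal rates lying between $1$ and $N_S$. Hence trees are bounded and
\begin{equation}\label{voter}
EN_S=1,\qquad EN_S^j\leq C_jS^{j-1}\quad(S\geq1).
\end{equation}
For $d\geq3$ we also have $P[N_S\geq1]\leq C/S$ by \cite{BG}. Applying the rules from the leaves of each tree to its root defines the stationary process $(M_t)_{t\in\R}$, jointly for all $q$.

Masses are built from the deposits by sums and the convex map $m\mapsto(m-1)_+$. So they are increasing in the deposits and have \emph{increasing differences}: a group of added monomers raises a mass by at least the sum of what they would achieve separately. A single added monomer raises the mass by one along its own path for a certain time, its \emph{lifetime}, and has no other effect.

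We often switch on \emph{extra deposits} at rate $\delta$ during some time interval, and write $\mu(t)$ for the mean extra mass per site at time $t$. Russo's formula for Poisson processes gives
\begin{equation}\label{russo}
\partial_\delta\mu(t)=\int P[\text{a monomer added at time $s$ is alive at time $t$}]\,ds,
\end{equation}
where $s$ runs over the part of the interval before $t$.

An \emph{increasing functional} is a nonnegative function of some trees, rooted at a common time, that can only increase when a further branch is attached. Masses and the numbers $N_S$ are examples.

\begin{Lemma}\label{na}
(i) Increasing functionals of the trees of two disjoint sets of sites have nonpositive covariance. This also holds with extra deposits.

(ii) (Sum rule.) Let $F(x)$ and $G(x)$ be the translates to $x$ of two square integrable increasing functionals of a single tree. Then
\[
\sum_{y\neq0}|\Cov(F(0),G(y))|\leq2\|F\|_2\|G\|_2.
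\]
\end{Lemma}
\begin{proof}
Part (i) extends the negative association proved in \cite{CRTZ}; a short proof is in Appendix \ref{a1}. By (i), the sum of $F$ over a box $Q$ has variance at most $|Q|EF^2$, and likewise for $G$. So the covariance of the two sums is at most $|Q|\|F\|_2\|G\|_2$ in modulus. Its diagonal terms obey the same bound, and all other terms are nonpositive. Divide by $|Q|$ and let $Q$ grow.
\end{proof}

\noindent\textbf{The tagged particle.} Let $\gamma$ be the path from $(0,0)$ and $X_t=M_t(\gamma_t)$. Let $\Delta_t$ be the mass that this particle absorbs at time $t$, either through an arrow pointing to it (an \emph{in-arrow}) or by jumping. For a time interval $I$ put
\[
U(I)=\sum_{t\in I}\Delta_t,\qquad Y(I)=U(I)+\#\{\text{deposition marks}\}-\#\{\text{evaporation marks}\},
\]
the marks being counted on $\gamma$ during $I$. Write $U_S,Y_S$ when $I=(0,S]$, and $U^\ell,Y^\ell$ when $\Delta_t$ is replaced by $\Delta_t\wedge\ell$. Then $X$ is the process $M_0(0)+Y$ reflected at zero. The process $Y$ does not depend on $M_0(0)$, and the marks on $\gamma$ are independent of $\gamma$ and $\Delta$.

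Let $\varphi\geq0$ be a function of the tagged particle up to time $t$, and $\varphi^y$ the same function for the path from $y$. By translation invariance,
\begin{equation}\label{mt}
E\big[\varphi\,g(M_t(\gamma_t+\cdot))\big]=E[F\,g(M_t)],\qquad F=\sum_{y\to0}\varphi^y.
\end{equation}
In particular $Eg(X_S)=E[N_S\,g(M)]$. If $\varphi$ is nondecreasing in $M_0(0)$ and in the increments of $Y$, then $F$ is an increasing functional. In that case Lemma \ref{na}(i) gives, for nondecreasing $g$,
\begin{equation}\label{restart}
E\big[\varphi\,g(Y((t,t+S]))\big]\leq E[\varphi]\,E[g(Y_S)].
\end{equation}
With extra deposits, the last factor refers to a particle tagged at time $t$.

Let $h_S(y)=P[y\to\gamma_S]$ and $H(S)=\sum_{y\neq0}h_S(y)\leq2S$. For $d\geq3$, standard estimates for the difference of two walks give
\begin{equation}\label{hit}
h_S(y)\leq C|y|^{2-d},\qquad h_S(e)\leq1-\kappa,\qquad H(S)=2\kappa S+O(S^{1/2}).
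\end{equation}
Changing $M_0(y)$ by one changes $Y$ by at most one, and only if $y\to\gamma_S$. The next lemma therefore bounds the influence of the particle's past on its future gains.

\begin{Lemma}\label{dec}
Let $d\geq3$ and $\eta=M_0\wedge L$. Let $F$ be an increasing functional of the tree of $(0,0)$. Let $G$ be a function of $(\eta(y))_{y\neq0}$ with Lipschitz constant at most $h_S(y)$ in the coordinate $y$. Then
\[
|\Cov(F,G)|\leq C\big(m_1\,EF\,EF^2\,E\eta(0)^2\big)^{1/3}.
\]
\end{Lemma}
\begin{proof}
Both $\sum_{y\neq0}h_S(y)\eta(y)\pm G$ are bounded and nondecreasing. So $|\Cov(F,G)|\leq\sum_{y\neq0}h_S(y)c(y)$, where $c(y)=-\Cov(F,\eta(y))\in[0,m_1EF]$. Use this bound on $c(y)$ for $|y|\leq R$, and the sum rule for $|y|>R$. By (\ref{hit}) the sum is at most $CR^2m_1EF+CR^{-1}\|F\|_2\|\eta(0)\|_2$. Optimize over $R>0$.
\end{proof}

Let $\nu$ be Lebesgue measure plus a unit atom at each jump time of $\gamma$. The following facts are proved in Appendix \ref{a2}.

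\begin{Lemma}\label{sink}
Suppose that $m_1<\infty$.

(i) Let $\varphi(0)=0$. If $\varphi$ is nondecreasing, then $E[\sum_{t\in I}\varphi(\Delta_t)\mid\gamma]\leq\nu(I)E\varphi(M)$. If $\varphi$ is bounded and monotone, then
\[
E\Big[\exp\sum_{t\in I}\varphi(\Delta_t)\Bigm|\gamma\Big]\leq\exp E\Big[\sum_{t\in I}(e^{\varphi(\Delta_t)}-1)\Bigm|\gamma\Big].
\]

(ii) The increments of $Y$ after time $t$ are stochastically dominated by those after time $0$. The law of $M_t(\gamma_t+e)$ decreases with $t$.

(iii) Extra deposits at rate $\delta$, with $\mu(t)\leq\mu$ on $I$, raise $EY(I)$ by at most $(2\mu+\delta)|I|$.
\end{Lemma}

\subsection{The drift vanishes at the critical point}\label{s2.2}
Suppose that $m_1<\infty$. By Lemma \ref{sink}(ii), $EU_S$ is subadditive. Define
\[
\bar u=\lim_{S\to\infty}EU_S/S,\qquad\beta=\beta(q)=p-q-\bar u.
\]
Then $EY_S\geq-\beta S$ and $EY_S/S\to-\beta$. If $q<q'$ and $m_1(q')<\infty$, Lemma \ref{sink}(iii) gives
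\begin{equation}\label{betaq}
q'-q\leq\beta(q)-\beta(q')\leq q'-q+2\big(m_1(q')-m_1(q)\big).
\end{equation}

For an integer $k\geq1$, let $\tau$ be the first zero of $Z_t=M_0(0)+k+Y_t$. Put $\pi(t)=P[\tau>t]$ and $\cE(t)=E[Z_t;\tau>t]$. When $k=1$, $\tau$ is the lifetime of a monomer added at $(0,0)$. By (\ref{restart}),
\begin{equation}\label{wald}
\cE(t+S)\leq\cE(t)+\pi(t)EY_S+E\big[-Y((\tau,t+S]);\,t<\tau\leq t+S\big].
\end{equation}
The last term is at most $pS(\pi(t)-\pi(t+S))$. If $EY_S\leq-bS$ with $b>0$, summing over consecutive windows gives
\begin{equation}\label{wald2}
b\int_t^\infty\pi(s)\,ds\leq\cE(t)+pS\,\pi(t).
\end{equation}
The same holds with extra deposits, provided that the bound on $EY_S$ holds whenever the particle is tagged.

\begin{Lemma}\label{crit}
In any dimension, suppose that $m_1(q)<\infty$. Then $\beta\geq0$, and if $\beta>0$ then $q<q_c$.
\end{Lemma}
\begin{proof}
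Suppose that $\beta<0$. By Lemma \ref{sink}(i) there is an $\ell$ with $EY_S^\ell\geq bS$ for all $S$, where $b>0$. Also $\|Y_S^\ell\|_2\leq C_\ell S$ for $S\geq1$. So $P[X_S\geq bS/2]$ is bounded away from zero. But by (\ref{mt}) it is at most $\|N_S\|_2P[M\geq bS/2]^{1/2}$, which tends to zero because $m_1<\infty$.

Suppose that $\beta>0$, and fix $b,S>0$ with $EY_S\leq-2bS$. Switch on extra deposits at time $0$. The first moment equation reads
\begin{equation}\label{first}
\mu'(t)=q+\delta-p\,s(t),
\end{equation}
where the occupation probability $s(t)$ increases to its stationary value at $q+\delta$. So $\mu$ is concave.

Fix $t$ with $4\mu(t)+\delta\leq b$, and stop the extra deposits at time $2t$. The mean extra mass then never exceeds $2\mu(t)$. By Lemma \ref{sink}(iii) and (\ref{wald2}), a monomer added at time $t$ has mean lifetime at most $C_0=(m_1+b+1+pS)/b$. For $r\leq t$, it is at least as likely to live for time $r$ as one added at time $t-r$. Hence $\partial_\delta\mu(t)\leq C_0$ by (\ref{russo}). By continuity in $\delta$ we get $\mu(t)\leq C_0\delta$ for all $t$, whenever $(4C_0+1)\delta<b$. Thus $m_1(q+\delta)<\infty$.
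\end{proof}

\noindent\textbf{Proof of Theorem \ref{t3}.} Suppose that $\|M\|_r<\infty$, where we may take $r=j/(j-1)$ with $j\geq2$ an integer. Then $\beta=0$ by Lemma \ref{crit}, so $EY_S\geq0$. The marks on $\gamma$ are independent of $U_S$. Jensen's inequality and the central limit theorem therefore give $EX_S\geq E(Y_S)_+\geq cS^{1/2}$ for large $S$. In $d=1$, $N_S$ is a simple random walk absorbed at zero, so $EN_S^j\leq C_jS^{(j-1)/2}$. Hence $EX_S=E[N_SM]\leq C_jS^{1/(2r)}\|M\|_r$, a contradiction. \qed

\medskip
From now on $d\geq3$. Transience gives the following estimates, which are also proved in Appendix \ref{a2}.

\begin{Lemma}\label{trans}
We have $m_1(q_c)<\infty$, and hence $\beta(q_c)=0$. Uniformly in $q\leq q_c$:

(i) $0\leq EY_S+\beta S\leq CS^{1/2}$ for all $S>0$.

(ii) $\big\|E[U(I)\mid\gamma]-\bar u|I|\big\|_j\leq C_j|I|^{1/2}\log(2|I|)$ for all $I$ with $|I|\geq1$.

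(iii) For $t\geq t_0\geq1$, the variables $M_t(\gamma_t+e)$ and $M_{t_0}(\gamma_{t_0}+e)$ can be coupled at mean distance at most $Ct_0^{-1/2}$.
\end{Lemma}

\subsection{Fluctuations}\label{s2.3}
Until Section \ref{s4.3} we take $q\in[q_c/2,q_c]$, and all constants are uniform in $q$. For $L\geq1$ define
\[
w(L)=E[M(M\wedge L)],\qquad W(L)=w(L)+\beta L,\qquad T(L)=L^2/W(L).
\]
One should think of $T(L)$ as the time needed for a mass to change by $L$. The function $W$ is nondecreasing, $W(L)/L$ is nonincreasing, and $c\leq W(L)\leq CL$. So $T$ is increasing and $cL\leq T(L)\leq CL^2$. Also
\begin{equation}\label{tails}
P[M\geq L]\leq w(L)/L^2\leq1/T(L),\qquad E[M;M>L]\leq w(L)/L\leq L/T(L).
\end{equation}
An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(L^{-n})$ for every $n$, where $L$ is the large parameter at hand.

\begin{Lemma}\label{conc}
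If $\ell\geq1$ and $1\leq|I|\leq T(\ell)$, then
\[
\|Y^\ell(I)\|_j\leq C_j\big(\ell+|I|^{1/2}\log(2\ell)\big).
\]
Fix $\epsilon>0$ and a window of length at most $T(\ell)$. Then w.o.p.\ $|Y^\ell(I)|\leq\ell^{1+\epsilon}$ for all subintervals $I$, and at most $\epsilon\log\ell$ of the $\Delta_t$ in the window exceed $\ell$.
\end{Lemma}
\begin{proof}
The ratio $\nu(I)/T(\ell)$ has bounded exponential moments of every order. Apply Lemma \ref{sink}(i) with $\varphi(m)=\pm(m\wedge\ell)/\ell$, using $e^x\leq1+x+x^2$ for $|x|\leq1$. This gives
\[
E\big[\exp\big(\pm(U^\ell(I)-E[U^\ell(I)\mid\gamma])/\ell\big)\bigm|\gamma\big]\leq\exp(\nu(I)/T(\ell)).
\]
Next, $0\leq E[U(I)-U^\ell(I)\mid\gamma]\leq\ell\,\nu(I)/T(\ell)$ by (\ref{tails}), and $\beta|I|\leq\ell$. The marks fluctuate by $O(|I|^{1/2})$. Lemma \ref{trans}(ii) now gives the moment bound.

The uniform bound follows from a union bound over integer endpoints, since the number of events on $\gamma$ in a unit interval is Poisson. Finally, Lemma \ref{sink}(i) with $\varphi=\lambda\ind_{(\ell,\infty)}$ shows that the number of absorptions above $\ell$ has bounded exponential moments of every order $\lambda$.
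\end{proof}

\noindent\textbf{Remark.} These events hold w.o.p.\ simultaneously for all paths starting in a space-time box whose side is a power of $\ell$. To see this, take a union bound over starting times in $\ell^{-n}\Z$. For large $n$, outside an event of arbitrarily small polynomial probability, no two Poisson points near the box are within time $\ell^{-n}$ of each other. Every path then meets the same events as one started at a grid time.

\begin{Lemma}\label{anti}
Let $\vartheta>0$. If $S=T(L)\geq1$ and $E(M\wedge L)^2\geq\vartheta W(L)$, then $E|Y_S-EY_S|\geq c_\vartheta L$.
\end{Lemma}
\begin{proof}
We first show that the tagged particle does not exhaust the supply of masses of any size.

\smallskip\noindent\textbf{Claim.} For $t\geq0$ and $k\geq1$, $P[M_t(\gamma_t+e)>k]\geq\kappa P[M>3k]-CT(k)^{-1.1}$.

\smallskip
We may assume that $k$ is large. Write $T=T(k)$, $t_0=T^{3/2}$, $r=T^{0.9}$ and $\rho=P[M>3k]\leq1/T$. By Lemmas \ref{sink}(ii) and \ref{trans}(iii), it suffices to bound $P[M_{t_0}(\gamma_{t_0}+e)>2k]$ from below. The error is at most $CT^{-3/4}/k\leq CT^{-5/4}$.

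Let $\xi$ count the sites that have mass above $3k$ at time $t_0-r$ and whose paths are at $\gamma_{t_0}+e$ at time $t_0$. The solution of $T(\ell)=r$ satisfies $\ell\leq kT^{-0.05}$. By Lemma \ref{conc} and the Remark, w.o.p.\ all these masses stay above $2k$. It remains to bound $P[\xi\geq1]\geq E\xi-E[\xi(\xi-1)]$.

A site at displacement $y$ from the tagged particle is carried to $\gamma_{t_0}+e$ with some probability $b(y)\leq Cr^{-3/2}$. Time reversal of the difference walk gives $\sum_yb(y)\geq\kappa$. By (\ref{mt}), the site has mass above $3k$ with probability $\rho-c(y)$, where $c(y)=-\Cov(N_{t_0-r}(0),\ind\{M(y)>3k\})$. The sum rule gives $\sum_yc(y)\leq C(t_0\rho)^{1/2}\leq CT^{1/4}$. Hence $E\xi\geq\kappa\rho-CT^{-1.1}$. By (\ref{mt}) and Lemma \ref{na}(i),
\[
E[\xi(\xi-1)]\leq\rho^2E[N_r(0)N_r(e)^2]\leq Cr\rho^2\leq CT^{-1.1}.
\]
This proves the claim.

\smallskip
Integrate the claim against $2k\,dk$, using $kT(k)^{-1.1}\leq CW(k)k^{-1.1}$. For every $\epsilon>0$ we get
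\[
E(M_t(\gamma_t+e)\wedge L)^2\geq\tfrac{\kappa}{9}E(M\wedge L)^2-\epsilon W(L)-C_\epsilon.
\]
Let $Q$ be the number of deposition marks on $\gamma$ in $[0,S]$, plus the sum of $(\Delta_t\wedge L)^2$ over the in-arrows in $[0,S]$. In-arrows have total rate one, so
\[
EQ\geq S\max\{q,\,c\vartheta W(L)-C_\vartheta\}\geq c_\vartheta L^2.
\]
Lemma \ref{sink}(i) gives $EQ^2\leq CL^4$. Therefore $P[Q\geq c_\vartheta L^2]\geq c_\vartheta$.

Consider the martingale $\Xi_t=E[Y_S\mid\mathcal F_t]-EY_S$, where $\mathcal F_t$ is generated by the Poisson points up to time $t$. It jumps by one at a deposition mark on $\gamma$. At an in-arrow, $Y$ gains $\Delta_t$ and the expected future gain falls by at most $h_S(e)\Delta_t$, so $\Xi$ jumps by at least $\kappa\Delta_t$. Thus $[\Xi]_S\geq\kappa^2Q$. Burkholder's inequality \cite{Burk}, $xP[[\Xi]_S\geq x^2]\leq3E|\Xi_S|$, completes the proof.
\end{proof}

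The next lemma shows that the fluctuations due to small masses are negligible compared with those due to large masses.

\begin{Lemma}\label{growth}
There is a $\sigma\in(0,1]$ such that $W(\ell)\leq C(\ell/L)^\sigma W(L)$ for all $1\leq\ell\leq L$.
\end{Lemma}
\begin{proof}
Let $L$ be large. Write $W=W(L)$, $S=T(L)$, $\Lambda=1+W^{-1}\log^2L$, $L_-=\epsilon L$ and $L_+=\Lambda L/\epsilon$. We show that, for a small constant $\epsilon$,
\begin{equation}\label{step}
W(L_+)\geq(1+\epsilon)W(L_-).
\end{equation}
If not, then $W(L_+)-W(L_-)\leq\epsilon W$, and so
\begin{equation}\label{flat}
E[M(M\wedge L_+);M>2L_-]+\beta L_+\leq2\epsilon W.
\end{equation}
In particular $\beta S$ and $S\,E[M;M>L]$ are at most $2\epsilon L$, and $E(M\wedge L)^2\geq W/2$. By Lemmas \ref{anti} and \ref{sink}(i),
\[
E(Y_S^L)_+\geq\tfrac12E|Y_S-EY_S|-\beta S-2S\,E(M-L)_+\geq(c-C\epsilon)L.
\]
By Lemma \ref{conc}, $E(Y_S^L-L_+)_+\leq\|Y^L_S\|_2^2/L_+\leq C\epsilon L$. Since $X_S\geq(Y^L_S)_+$, it follows that $E[X_S\wedge L_+]\geq(c-C\epsilon)L$. On the other hand, (\ref{mt}) and (\ref{flat}) give
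\[
E[X_S\wedge L_+]=E[N_S(M\wedge L_+)]\leq2L_-+\|N_S\|_2(2\epsilon W)^{1/2}\leq C\epsilon^{1/2}L.
\]
For small $\epsilon$ this is a contradiction, which proves (\ref{step}).

Since $\Lambda\leq C\log^2L$, (\ref{step}) gives $W(L\log^3L)\geq(1+\epsilon)W(L)$ for large $L$. Iterating, $W(L)\geq c\exp(c\log L/\log\log L)$. So in fact $\Lambda\leq2$ for large $L$. Then (\ref{step}) gives $W(2L/\epsilon^2)\geq(1+\epsilon)W(L)$ for large $L$, and the lemma follows.
\end{proof}

In particular $W(L)\geq cL^\sigma$, and the moment bound in Lemma \ref{conc} simplifies to $C_j\ell$.

\section{The mass distribution}\label{s3}
Section \ref{s3.1} shows that the stationary law nearly solves a rate equation at large masses. Section \ref{s3.2} solves that equation.

\subsection{An approximate rate equation}\label{s3.1}
Let $M'$ be an independent copy of $M$. For a $C^1$ function $f$ on $[0,\infty)$ with $f(0)=0$ and bounded derivative, put
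\begin{gather*}
\Gamma(x,y)=f(x+y)-f(x)-f(y)-f'(x)y-f'(y)x,\\
\cM(f)=-\beta Ef'(M)+\kappa E\Gamma(M,M').
\end{gather*}
The linear terms are removed from $\Gamma$ because they are already counted in the drift.

\begin{Proposition}\label{key}
Let $L\geq1$. Let $f\in C^2$ be supported in $[L,4L]$, with $|f^{(j)}|\leq L^{-j}$ for $j=0,1,2$. Then
\[
|\cM(f)|\leq CL^{-c}\,w(L)W(L)/L^4.
\]
\end{Proposition}
\begin{proof}
We may assume that $L$ is large. Put
\[
a=\sigma/6,\quad\epsilon=a\sigma/16,\quad\ell=L^{1-a},\quad S=T(\ell),\quad\zeta=\ell L^\epsilon,\quad\varrho=w(L)/L^2.
\]
We shall prove that
\begin{equation}\label{goal}
S|\cM(f)|\leq CL^{8\epsilon}\omega,\qquad\text{where }\omega=\varrho\,(\ell/L)^2.
\end{equation}
This suffices, because $\omega/S=w(L)W(\ell)/L^4$ and $W(\ell)\leq CL^{-a\sigma}W(L)$. Since $S\leq C\ell^{2-\sigma}$, both $\varrho L^{-1/3}$ and $\varrho S^{1/2}/L$ are $O(\omega)$. Since $\varrho\geq cL^{-2}$, so is the contribution of an exceptional event to the mean of any variable with polynomially bounded second moment.

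\smallskip\noindent\textbf{Step 1: Light particles only shift the masses slightly.} Let $\tilde M$ be the process started at time $0$ from $\eta=M_0\wedge5L$, with the same arrows and marks. Let $\tilde Y^y$ be the analogue of $Y_S$ for $\tilde M$ along the path from $y$. Let $\cH$ be the set of sites $y$ with $\eta(y)>\ell$ and $y\to0$ at time $S$. In Appendix \ref{a3} we deduce from Lemma \ref{conc} that w.o.p.
\begin{enumerate}
\item[(G1)] $|\cH|\leq L^\epsilon$ and $\big|\tilde M_S(0)-\sum_{y\in\cH}\eta(y)\big|\leq\zeta$;
\item[(G2)] $\tilde M_S(0)=\eta(y)+\tilde Y^y$ for each $y\in\cH$ with $\eta(y)\geq L$;
\item[(G3)] $f(\tilde M_S(0))=f(M_S(0))$, and $\tilde Y^0=Y_S-\sum_{y\neq0,\,y\to\gamma_S}(M_0(y)-5L)_+$.
\end{enumerate}

\smallskip\noindent\textbf{Step 2: Expand the stationarity relation.} Define
\[
D=f(\tilde M_S(0))-\sum_{y\to0}\big[f(\eta(y))+f'(\eta(y))\tilde Y^y\big]-\sum_{\{y,y'\}\subset\cH}\Gamma(\eta(y),\eta(y')).
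\]
Work on the event in Step 1. List the masses $\eta(y)$, $y\in\cH$, as $x_1\geq x_2\geq\cdots$, followed by zeros. Put $x=\sum_ix_i$ and $\tilde M_S(0)=x+z$, so that $|z|\leq\zeta$. If $x_1<L^{1-2\epsilon}$ then every term of $D$ vanishes. In general, (G2) gives
\begin{align*}
D={}&\Big[f(x+z)-f(x)-z\sum_if'(x_i)\Big]+\Big[f(x)-f(x_1)-\sum_{j\geq2}\big(f(x_1+x_j)-f(x_1)\big)\Big]\\
&-\sum_{2\leq i<j}\big[f(x_i+x_j)-f(x_i)-f(x_j)\big].
\end{align*}
Using $|f''|\leq L^{-2}$ and $f(0)=f'(0)=0$, we obtain
\[
|D|\leq CL^{2\epsilon-2}(\zeta^2+\zeta x_2+x_2x_3)\,\ind\{x_1\geq L^{1-2\epsilon}\}.
\]
Bound the right side by sums over one, two or three distinct sites leading to $0$. The arrows after time $0$ are independent of $M_0$. By (\ref{tails}), $P[M\geq L^{1-2\epsilon}]\leq L^{4\epsilon}\varrho$ and $E[M;M>\ell]\leq\ell/S$. Lemma \ref{na}(i) and (\ref{voter}) therefore give
\[
E|D|\leq CL^{6\epsilon-2}\varrho\,\big(\zeta^2+\zeta\,(\ell/S)EN_S^2+(\ell/S)^2EN_S^3\big)+C\omega\leq CL^{8\epsilon}\omega.
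\]

We may extend the last sum in $D$ to all pairs leading to $0$. Indeed, $|\Gamma(x,y)|\leq y^2L^{-2}\ind\{x\geq L/2\}$ for $y\leq\ell$. So the new pairs contribute at most $CH(S)\varrho\,w(\ell)/L^2\leq C\omega$ in mean. By (G3) and stationarity, the means of $f(\tilde M_S(0))$ and $\sum_{y\to0}f(\eta(y))$ differ by $O(\omega)$. Translation invariance now gives
\begin{equation}\label{balance}
E[f'(\eta(0))\tilde Y^0]+\tfrac12\sum_{y\neq0}h_S(y)\,E\Gamma(\eta(0),\eta(y))=O(L^{8\epsilon}\omega).
\end{equation}

\smallskip\noindent\textbf{Step 3: Decouple the first term.} The function $f'$ is the difference of two nondecreasing functions lying between $0$ and $3L^{-1}\ind_{[L,\infty)}$. Also $E\eta(0)^2\leq5\varrho L^2$. Lemma \ref{dec} with $G=E[\tilde Y^0\mid\eta]$ gives
\[
|\Cov(f'(\eta(0)),\tilde Y^0)|\leq C\varrho L^{-1/3}\leq C\omega.
\]
The error in the second identity of (G3) is never more than the number of evaporation marks in the tree of $(\gamma_S,S)$ after time $0$. So (G3), (\ref{hit}) and Lemma \ref{trans}(i) give
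\[
E\tilde Y^0=-\beta S-2\kappa S\,E(M-5L)_++O(S^{1/2}).
\]
Since $E|f'(M)|\leq\varrho/L$, the first term in (\ref{balance}) equals
\begin{equation}\label{term1}
-S\,Ef'(M)\,\big(\beta+2\kappa E(M-5L)_+\big)+O(\omega).
\end{equation}

\smallskip\noindent\textbf{Step 4: Decouple the second term.} The function $\Gamma$ vanishes on both axes. Its mixed derivative $f''(x+y)-f''(x)-f''(y)$ is at most $3L^{-2}$ in modulus, and vanishes unless $x\vee y\geq L/2$. The covariances of $\ind\{\eta(0)>x\}$ and $\ind\{\eta(y)>x'\}$ are all nonpositive. Integrating them against the mixed derivative gives
\[
\big|E\Gamma(\eta(0),\eta(y))-E\Gamma(M\wedge5L,M'\wedge5L)\big|\leq-6L^{-2}\Cov\big((\eta(0)-L/2)_+,\eta(y)\big).
\]
Multiply by $h_S(y)$ and sum. Lemma \ref{dec} with $G=\sum_{y\neq0}h_S(y)\eta(y)$ bounds the result by $C\varrho L^{-1/3}$. Moreover $E|\Gamma(M\wedge5L,M'\wedge5L)|\leq C\varrho/L$. By (\ref{hit}), the second term in (\ref{balance}) equals
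\begin{equation}\label{term2}
\kappa S\,E\Gamma(M\wedge5L,M'\wedge5L)+O(\omega).
\end{equation}
Finally, since $f$ vanishes beyond $4L$,
\[
E\Gamma(M,M')=E\Gamma(M\wedge5L,M'\wedge5L)-2Ef'(M)\,E(M-5L)_+.
\]
So (\ref{term1}) and (\ref{term2}) add up to $S\cM(f)+O(\omega)$. This proves (\ref{goal}).
\end{proof}

\subsection{Proof of Theorem \ref{t2} and of the tail asymptotics}\label{s3.2}
Put $R(\lambda)=\kappa v(\lambda)^2+\beta v(\lambda)$. The function $v$ is increasing and concave, with $v(0)=0$. Hence $R$ is increasing, $R(0)=0$ and $0\leq\lambda R'\leq2R$. Also
\begin{equation}\label{vw}
v(1/L)\asymp w(L)/L,\qquad R(1/L)\asymp w(L)W(L)/L^2.
\end{equation}
For $g_\lambda(m)=e^{-\lambda m}-1+\lambda m$, a direct computation gives
\[
\cM(g_\lambda)=\lambda^2\big(R(\lambda)-\beta m_1-\kappa m_1^2\big).
\]
Apply $\lambda^4\partial_\lambda^2\lambda^{-2}$ to both sides. We obtain
\[
\cM(\psi(\lambda\,\cdot))=\lambda^4R''(\lambda),\qquad\psi(z)=(z^2+4z+6)e^{-z}+2z-6.
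\]
The point of this choice is that $\psi$ vanishes to fourth order at $0$, yet grows only linearly.

Let $\lambda\leq1$. Use a smooth partition of unity to split $\psi(\lambda\,\cdot)$ into one piece supported in $[0,2]$ and pieces supported in $[L,4L]$, for $L=1,2,4,\ldots$ Since $m_1<\infty$, dominated convergence allows $\cM$ to be summed term by term. The first piece contributes $O(\lambda^4)$. The piece at scale $L$ is $C\min\{(\lambda L)^4,\lambda L\}$ times a function as in Proposition \ref{key}. Hence
\[
\lambda^4|R''(\lambda)|\leq C\lambda^4\sum_{L\leq1/\lambda}L^{-c}w(L)W(L)+C\lambda\sum_{L>1/\lambda}L^{-1-c}R(1/L).
\]
In the first sum use $w(L)\leq w(1/\lambda)$ and Lemma \ref{growth}. In the second use $R(1/L)\leq R(\lambda)$. With a smaller $c$, this gives
\[
|R''(\lambda)|\leq C\lambda^{c-2}R(\lambda).
\]
Now $\lambda R'-R$ tends to $0$ as $\lambda\downarrow0$, and has derivative $\lambda R''$. Since $R$ is increasing, it follows that $|\lambda R'-R|\leq C\lambda^cR$. Equivalently,
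\[
\Big|\frac{d}{d\lambda}\log\frac{R(\lambda)}{\lambda}\Big|\leq C\lambda^{c-1}.
\]
The right side is integrable at $0$, and $R(1)\asymp1$. So $R(\lambda)/\lambda=B+O(\lambda^c)$ with $B\asymp1$. The statement about $\beta$ follows from Lemma \ref{trans} and (\ref{betaq}). This proves Theorem \ref{t2}. \qed

\medskip
For $q<q_c$, letting $\lambda\downarrow0$ in Theorem \ref{t2} gives
\begin{equation}\label{m2}
m_2=2B/\beta.
\end{equation}
As $q\uparrow q_c$, monotone convergence and (\ref{betaq}) show that $\beta\to0$ and that $R(\lambda)$ converges to its critical value. The error in Theorem \ref{t2} is uniform, so $B(q)\to B(q_c)$. Define
\[
A=\big(B(q_c)/4\pi\kappa\big)^{1/2}.
\]
Then the quantity $K$ in Theorem \ref{t1} is asymptotic to $4\kappa B/\beta^2$.

Let $m\to\infty$ and $q\uparrow q_c$ with $m/K\to x<\infty$. We also allow $q=q_c$, with $x=0$. Solving the quadratic in Theorem \ref{t2} gives, for every $\lambda>0$,
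\begin{align*}
\int_0^\infty(1-e^{-\lambda y})\,m^{3/2}P[M>my]\,dy=m^{1/2}v(\lambda/m)&\to2A\sqrt\pi\,\big(\sqrt{\lambda+x}-\sqrt x\big)\\
&=\int_0^\infty(1-e^{-\lambda y})\,Ay^{-3/2}e^{-xy}\,dy.
\end{align*}
These functions of $\lambda$ are concave, so their derivatives converge too. By the continuity theorem for Laplace transforms \cite[XIII.1]{Feller}, the measures $m^{3/2}P[M>my]\,dy$ converge vaguely on $(0,\infty)$. Their densities are monotone and so converge pointwise. Taking $y=1$ proves Theorem \ref{t1}(i) and the tail formula in Theorem \ref{t1}(ii).

\section{Dependence on the deposition rate}\label{s4}
Section \ref{s4.1} shows that an added monomer survives for time $t$ with probability of order $t^{-2/3}$, up to times of order $\beta^{-3}$. Sections \ref{s4.2}--\ref{s4.4} deduce the rest of Theorem \ref{t1}.

\subsection{The lifetime of a monomer}\label{s4.1}
Theorem \ref{t2} and (\ref{vw}) give $w(L)\asymp\min\{L^{1/2},1/\beta\}$. So $E(M-L)_+\leq CL^{-1/2}$ for all $L\geq1$. For $L$ up to any fixed multiple of $\beta^{-2}$ we have $W(L)\asymp L^{1/2}$ and $T(L)\asymp L^{3/2}$. We record four consequences, valid for $1\leq S\leq\beta^{-3}$.
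\begin{enumerate}
\item[(a)] W.o.p.\ $Y(I)>-S^{0.67}$ for all subintervals $I$ of a given window of length $S$.
\item[(b)] $E(Y_S-zS^{2/3})_+\leq Cz^{-1/4}S^{2/3}$ for $z\geq1$.
\item[(c)] $E\sup_{s\leq S}(-Y_s)\leq CS^{2/3}$.
\item[(d)] $P[Y_S\leq-cS^{2/3}]\geq c$, provided that $S\geq C$.
\end{enumerate}
Lemma \ref{conc}, with $\ell$ a multiple of $S^{2/3}$, gives (a) and $\|Y(I)_-\|_2\leq C|I|^{2/3}$ for $1\leq|I|\leq S$. For (b), truncate at $\ell=z^{1/2}S^{2/3}$, and use $\|Y^\ell_S\|_3\leq C\ell$ and $E(U_S-U_S^\ell)\leq CS\ell^{-1/2}$.

For (c), cut $[0,S]$ dyadically down to intervals of length of order one. The largest $Y(I)_-$ among the $2^i$ intervals of level $i$ has mean at most $C2^{i/2}(2^{-i}S)^{2/3}$, which is summable. The evaporation marks within one of the finest intervals add $O(S^{1/2})$.

For (d), choose $L$ with $T(L)=S$. For a small constant $\epsilon$ we have $E(M\wedge L)^2\geq w(\epsilon L)-\epsilon w(L)\geq cW(L)$. Lemmas \ref{anti} and \ref{trans}(i) then give $E(Y_S)_-\geq cS^{2/3}$, and the second moment bound above finishes the argument.

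\begin{Proposition}\label{life}
Let $1\leq t_0\leq\beta^{-3}$, and recall $\pi$ and $\cE$ from Section \ref{s2.2}.

(i) There is an $\epsilon_0>0$ with the following property. Allow extra deposits, on any time interval, with $\delta+\sup_{t\leq t_0}\mu(t)\leq\epsilon_0t_0^{-1/3}$. Then for all $k\geq1$ and $t\leq t_0$,
\[
\cE(t)\leq Ck,\qquad\pi(t)\leq Ckt^{-2/3}.
\]

(ii) Without extra deposits and with $k=1$, $\pi(t_0)\geq ct_0^{-2/3}$ provided that $t_0\leq c\beta^{-3}$.
\end{Proposition}
\begin{proof}
(i) Extra deposits only increase $Y$, so (a) remains true. If $\epsilon_0$ is small, Lemma \ref{sink}(iii) and Markov's inequality show that (d) remains true as well.

To survive a window $(t,t+S]$, the particle needs either $Z_t>cS^{2/3}$ or an increment above $-cS^{2/3}$. By (d) and (\ref{restart}),
\[
\pi(t+S)\leq C\cE(t)S^{-2/3}+(1-c)\pi(t).
\]
Put $\cE^*(t)=\sup_{s\leq t}\cE(s)\geq1$. Cutting $[t,2t]$ into a large fixed number of windows gives $\pi(2t)\leq\frac14\pi(t)+C\cE^*(2t)t^{-2/3}$ for $t\geq C$. Since $2^{2/3}<4$, induction yields
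\begin{equation}\label{piE}
\pi(t)\leq C\cE^*(t)\,t^{-2/3}.
\end{equation}

Now cut $[t,2t]$ into $\lceil t^{0.05}\rceil$ equal windows, of length $S\leq t^{0.95}$. Apply (\ref{wald}) to each of them, and to a final partial window if necessary. Each window has mean increment at most $CS^{1/2}+2\epsilon_0t_0^{-1/3}S$. By (a), the variable in the last term of (\ref{wald}) is w.o.p.\ at most $t^{0.65}$, and it never exceeds the number of evaporation marks on $\gamma$ in the window. Hence, for $t\leq s\leq2t\wedge t_0$,
\[
\cE(s)\leq\cE(t)+C\pi(t)\big(t^{0.65}+t_0^{-1/3}t\big)+Ct^{-1}.
\]
With (\ref{piE}) this gives $\cE^*(2t\wedge t_0)\leq\cE^*(t)\big(1+Ct^{-1/60}+C(t/t_0)^{1/3}\big)$. The product of these factors over dyadic $t\leq t_0$ is bounded, and $\cE^*(1)\leq Ck$. This proves (i).

(ii) We may take $t_0$ to be a power of two. In this part put $Z_t=k+Y((1,t])$ for $t\geq1$. Let $\tau_k$ be its first zero and $\pi_k(t)=P[\tau_k>t]$. A monomer added at $(0,0)$ lives at least until $\tau_k$ if $\gamma$ meets $k$ deposition marks and no evaporation mark during $[0,1]$. That event is independent of $\tau_k$. So it suffices to bound $\pi_k(t_0)$ for one fixed $k$. By (i) and Lemma \ref{sink}(ii), $\pi_k(t)\leq\min\{1,Ckt^{-2/3}\}$.

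Let $F_s(x)$ count the sites $y\to x$ whose own time $\tau_k$ exceeds $s$. Two such paths were both alive when they met. So Lemma \ref{na}(i) gives
\begin{equation}\label{pairs}
EF_s^2\leq1+2\int_0^sE[F_r(0)F_r(e)]\,dr\leq1+2\int_0^s\pi_k(r)^2\,dr\leq Ck^{3/2}.
\end{equation}

For dyadic $t<t_0$, cut $[t,2t]$ into windows as in (i), and put $\zeta=t^{0.65}$. Consider one window $(s,s+S]$ and the event $\Omega=\{\tau_k>s,\,Z_s>\zeta\}$. Let $\tilde Y\leq Y((s,s+S])$ be the increment obtained when all masses at time $s$ are truncated at $t^{0.7}$. By (a), w.o.p.\ there is no death in the window on $\Omega$. If there is one, $Z_s$ is at most the number of evaporation marks on $\gamma$ in the window. Therefore
\[
E[(Z_{s+S}-\zeta)_+;\tau_k>s+S]\geq E[(Z_s-\zeta)_+;\tau_k>s]+E[\tilde Y;\Omega]-Ct^{-1}.
\]
For a particle tagged at time $s$, the mean of $\tilde Y$ would be at least $-\beta S-2SE(M-t^{0.7})_+\geq-\beta S-Ct^{0.6}$. Apply (\ref{mt}) with $\varphi=\ind_\Omega$, and then Lemma \ref{dec} and (\ref{pairs}). This gives
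\[
E[\tilde Y;\Omega]\geq-\pi_k(t)(\beta S+Ct^{0.6})-C\big(kt^{-2/3}\cdot k^{3/2}\cdot t^{0.35}\big)^{1/3}.
\]
Sum over the windows, and include the cost of raising $\zeta$ at time $2t$. The total loss between times $t$ and $2t$ is at most
\[
C\pi_k(t)(t^{0.65}+\beta t)+Ck^{5/6}t^{-0.05}.
\]
Its sum over dyadic $t<t_0$ is at most $C(k^{0.975}+k\beta t_0^{1/3})$. The starting value at time $1$ is $k-1$. If $k$ is a large constant and $\beta t_0^{1/3}$ is small, we conclude that
\begin{equation}\label{kept}
E[Z_{t_0};\tau_k>t_0]\geq k/2.
\end{equation}

It remains to check that this mean is not carried by very large masses. Write $Z_{t_0}=k+\sum_iY((t_i,2t_i])$, where $t_i=2^{-i}t_0$ and $1\leq i\leq\log_2t_0$. Put $z_i=2^{i/3}z$. By (\ref{restart}) and (b),
\[
E\big[(Y((t_i,2t_i])-z_it_i^{2/3})_+;\tau_k>t_i\big]\leq Ckz_i^{-1/4}.
\]
Summing over $i$ gives $E[Z_{t_0};\tau_k>t_0]\leq(k+Czt_0^{2/3})\pi_k(t_0)+Ckz^{-1/4}$. Take $z$ to be a large constant and compare with (\ref{kept}).
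\end{proof}

From now on $k=1$.

\subsection{Proof of Theorem \ref{t1}(ii)}\label{s4.2}
Let $\delta=q_c-q>0$ be small, so that $\beta$ is small. By (\ref{russo}), $m_1(q_c)-m_1(q)$ is the integral of $E\tau$ over deposition rates in $[q,q_c]$. We claim that
\begin{equation}\label{chi}
E\tau\asymp1/\beta,\qquad\beta\asymp\delta^{1/2}.
\end{equation}
Together with (\ref{m2}), this gives the remaining assertions of Theorem \ref{t1}(ii).

Proposition \ref{life} shows that $\int_0^{\beta^{-3}}\pi(t)\,dt\asymp1/\beta$. By Lemma \ref{trans}(i), $EY_S\leq-\beta S/2$ for $S=C\beta^{-2}$. So (\ref{wald2}) at $t=\beta^{-3}$ bounds the rest of the integral by $C/\beta$. This proves the first part of (\ref{chi}).

By (\ref{betaq}), $\beta$ is then locally Lipschitz below $q_c$, with $|\beta'|\leq C/\beta$. Since $\beta\to0$ as $q\uparrow q_c$, we get $\beta^2\leq C\delta$.

For the reverse bound, put $t_0=c\beta^{-3}$ and $S=t_0^{0.9}$. Consider the space-time points with times in $[-t_0,-t_0/2]$. Call such a point \emph{useful} if a single monomer added there is alive at time $0$ at a site $y\neq0$ with $y\to\gamma_S$, and is still alive at time $S$. Such a monomer raises $Y_S$ by one. By increasing differences, raising the deposition rate from $q$ to $q_c$ raises $EY_S$ by at least $\delta$ times the expected measure of the useful points.

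Without the requirement of survival to time $S$, this expected measure would be
\[
H(S)\int_{t_0/2}^{t_0}\pi(t)\,dt\geq cS/\beta.
\]
That requirement removes at most $E[N_SV]$, by (\ref{mt}). Here $V$ is the measure of those points, among the ones considered, that lie in the tree of $(0,S)$ and whose monomers die during $(0,S]$. We have
\[
EV=\int_{t_0/2}^{t_0}(\pi(t)-\pi(t+S))\,dt\leq S\pi(t_0/2)\leq CS\beta^2.
\]
By (\ref{voter}), $N_S\leq St_0^{0.01}$ w.o.p., and $V$ has polynomially bounded moments. Hence $E[N_SV]=o(S/\beta)$. Lemma \ref{trans}(i), at $q$ and at $q_c$, now gives
\[
c\delta S/\beta\leq\beta S+CS^{1/2}\leq C\beta S.
\]
Thus $\delta\leq C\beta^2$, which completes the proof of (\ref{chi}). \qed

\subsection{Proof of Theorem \ref{t1}(iii)}\label{s4.3}
Take the stationary process at $q_c$, and switch on extra deposits at rate $\delta=q-q_c>0$ at time $0$. By (\ref{first}), $\mu'(t)$ decreases to $J=J(q)$. So $\mu(t)/t$ also decreases to $J$.

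\smallskip\noindent\textbf{Upper bound.} As long as $\delta+\mu(t)\leq\epsilon_0t^{-1/3}$, (\ref{russo}) and Proposition \ref{life}(i) give $\partial_\delta\mu(t)\leq Ct^{1/3}$. By continuity in $\delta$, it follows that $\mu(t)\leq C\delta t^{1/3}$ whenever $t\geq1$ and $\delta\leq ct^{-2/3}$. Taking $t=(c/\delta)^{3/2}$ gives $J\leq\mu(t)/t\leq C\delta^2$.

\smallskip\noindent\textbf{Lower bound.} Let $\mu_1(t)$ be the mean extra mass when the extra deposits act only during $[0,t_0]$. It decreases after time $t_0$ to a limit $\mu_1(\infty)$. By increasing differences, $\mu(nt_0)\geq n\mu_1(\infty)$ for all $n$. So $J\geq\mu_1(\infty)/t_0$. By (\ref{russo}) and Proposition \ref{life}(ii),
\[
\mu_1(2t_0)\geq\delta\int_{t_0}^{2t_0}\pi(t)\,dt\geq c\delta t_0^{1/3}.
\]

We now bound the later losses. At a time $t\geq2t_0$, all the extra mass sits at sites with $N_{t/2}\geq1$. It evaporates only at marks where the critical process has mass zero. The number of such marks on a path is at most the depth of the running minimum of $Y$ along it. Hence
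\[
\mu_1(t)-\mu_1(2t)\leq E\Big[F\,\sup_{s\leq t}(-Y_s)\Big],\qquad F=\ind\{N_{t/2}\geq1\},
\]
where $F$ refers to the tree of $(0,0)$ and $EF\leq C/t$.

Truncate the masses at time $0$ at $t^{2/3}$. This increases the supremum. By (c), its mean is still at most $Ct^{2/3}+2tE(M-t^{2/3})_+\leq Ct^{2/3}$. By Lemma \ref{dec}, its covariance with $F$ is at most $C(t^{-2}t^{1/3})^{1/3}=Ct^{-5/9}$. So $\mu_1(t)-\mu_1(2t)\leq Ct^{-1/3}$. Summing over $t=2t_0,4t_0,\ldots$ gives
\[
J\geq c\delta t_0^{-2/3}-Ct_0^{-4/3}.
\]
Taking $t_0$ to be a large multiple of $\delta^{-3/2}$ yields $J\geq c\delta^2$. \qed

\subsection{Proof of Theorem \ref{t1}(iv)}\label{s4.4}
The process started empty agrees with the stationary process at $(0,t)$ unless $N_t\geq1$. That event has probability at most $C/t$, which is $o(m^{-3/2})$ when $m/t^{2/3}\to0$. The first assertion now follows from Theorem \ref{t1}(i).

For the second, fix $z>0$ and put $\delta=z/m$. The process started empty is dominated by the stationary process at $q_c-\delta$ with extra deposits at rate $\delta$ from time $0$. That process is in turn dominated by the critical stationary process. So $\mu(t)\leq C\delta t^{1/3}$, by (\ref{russo}) and Proposition \ref{life}(i). By Theorem \ref{t1}(ii) and Markov's inequality, for large $m$,
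\[
m^{3/2}P[M_t(0)>m]\leq Ce^{-cz}+Cz\,(t^{2/3}/m)^{1/2}.
\]
Let $m/t^{2/3}\to\infty$ and then $z\to\infty$. \qed

\section{Appendix: remaining proofs}\label{s5}
\subsection{Proof of Lemma \ref{na}(i)}\label{a1}
By truncation we may assume that the two functionals $F$ and $G$ are bounded. Let $\mathcal G_s$ be generated by the Poisson points after time $s$. Let $D_zF$ be the change in $F$ when a point $z$, with time $s(z)$, is added. The covariance identity for Poisson processes \cite{LP}, with time reversed, states that
\[
\Cov(F,G)=E\int E[D_zF\mid\mathcal G_{s(z)}]\,E[D_zG\mid\mathcal G_{s(z)}]\,dz,
\]
where $dz$ is the intensity measure.

The tree that contains a given point $(x,s)$ is determined by $\mathcal G_s$. A mark changes only the tree containing it, so marks contribute nothing to the integral. An arrow from $x$ to $y$ at time $s$ detaches the branch below $(x,s)$ from its tree and attaches it at $(y,s)$. It can affect both $F$ and $G$ only if it moves this branch from one family of trees to the other. In that case one functional can only increase and the other can only decrease. So the integrand is nonpositive. \qed

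\subsection{Proof of Lemmas \ref{sink} and \ref{trans}}\label{a2}
Given $\gamma$, the arrows and marks at points off $\gamma$ are still Poisson. We may therefore realize $(\gamma,\Delta)$ as follows. Take a stationary process $M_t$ and an independent random walk $\gamma$. Let $M^s_t$ follow the same arrows and marks, except that from time $s$ onwards any mass at $\gamma_t$ is removed at once. Then $\Delta_t$ is the mass removed from $M^0$ through an in-arrow or a jump of $\gamma$. Clearly $M^0\leq M^s\leq M$. This gives the first bound in Lemma \ref{sink}(i), and also Lemma \ref{sink}(ii).

Extra mass evaporates only where the underlying mass is zero. Since $M^0\leq M$, extra deposits therefore raise $M^0$ by no more than they raise $M$. As $E\nu(I)=2|I|$, this gives Lemma \ref{sink}(iii).

For the exponential bound, fix $\gamma$ and cut $I$ into blocks. The sum $\xi_i$ of $\varphi(\Delta_t)$ over block $i$ is a monotone functional of the forest of points whose paths first meet $\gamma$ in that block. These forests are disjoint, and the argument of Appendix \ref{a1} applies to them. So
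\[
E\Big[\prod_ie^{\xi_i}\Bigm|\gamma\Big]\leq\prod_iE[e^{\xi_i}\mid\gamma]\leq\exp\sum_iE[e^{\xi_i}-1\mid\gamma].
\]
Let the mesh tend to zero and use dominated convergence. This completes the proof of Lemma \ref{sink}.

Now let $d\geq3$. For $s\leq t$, the difference $M^s_t(x)-M^0_t(x)$ is at most the total mass removed from $M^0$ during $[0,s]$ at points whose paths lead to $(x,t)$. The path leaving such a point is independent of the past. After time $r$ it is at a given site with probability at most $C(1+r)^{-3/2}$.

Take $s=t$ and $x=\gamma_t+e$, and integrate over $t\leq S$. The total mass removed has mean $m_1+qS+EU_S$, so for $q<q_c$ we get
\[
m_1S\leq EU_S+C(m_1+qS+EU_S).
\]
Divide by $S$ and let $S\to\infty$. Lemma \ref{crit} gives $\bar u\leq p-q$, so $m_1\leq C$. By monotone convergence this also holds at $q_c$, and then $\beta(q_c)=0$ by Lemma \ref{crit}. The same estimate on $M^s-M^0$ now gives
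\begin{equation}\label{ghost}
0\leq E[M^s_t(x)-M^0_t(x)\mid\gamma]\leq C(1+t)^{-3/2}+C\int_0^s(1+t-r)^{-3/2}\,\nu(dr).
\end{equation}
With $s=t-t_0$ this proves Lemma \ref{trans}(iii).

Let $u(I)$ be the conditional mean, given $\gamma$, of the mass absorbed during $I$ when removal starts at the left endpoint of $I$. It depends only on the increments of $\gamma$ in $I$. For $I$ followed immediately by $I'$, put
\[
\iota(I,I')=u(I)+u(I')-u(I\cup I')\geq0.
\]
Integrate (\ref{ghost}) against $\nu(dt)$ over $I'$, cut time into unit intervals and use Minkowski's inequality. This gives
\[
\|\iota(I,I')\|_j\leq C_j|I'|^{1/2}\qquad(|I'|\geq1),
\]
whatever the length of $I$. In particular $2EU_S-EU_{2S}\leq CS^{1/2}$ for $S\geq1$. Summing over $S,2S,4S,\ldots$ proves Lemma \ref{trans}(i) for $S\geq1$. For $S<1$ it follows from $EU_S\leq2m_1S$.

For Lemma \ref{trans}(ii) we use a dyadic decomposition, as Le Gall \cite{LeGall} does for the range of a random walk. Halve $I$ repeatedly until the pieces have length in $[1,2)$. Then $u(I)$ is the sum of $u$ over the finest pieces, minus one sum of terms $\iota$ for each level. The terms at a level with pieces of length $r$ are independent. There are $O(|I|/r)$ of them, each with $L^j$ norm $O(r^{1/2})$. By the Marcinkiewicz--Zygmund inequality, their centred sum has $L^j$ norm $O(|I|^{1/2})$. The same holds for the sum over the finest pieces, and there are $O(\log(2|I|))$ levels. Finally, $Eu(I)=\bar u|I|+O(|I|^{1/2})$ and $E[U(I)\mid\gamma]=u(I)-\iota([0,\inf I],I)$. \qed

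\subsection{Proof of (G1)--(G3)}\label{a3}
Put $\zeta_0=\ell L^{\epsilon/4}$. W.o.p.\ the trees of $(0,S)$ and $(\gamma_S,S)$ stay within distance $L^3$ of the origin during $[0,S]$. By Lemma \ref{conc} and the Remark after it, w.o.p.\ every path in these trees has $|Y^\ell(I)|\leq\zeta_0$ for all $I\subset[0,S]$, and at most $n=\frac\epsilon4\log_2L$ absorptions above $\ell$.

By (\ref{voter}), $N_S\leq SL^{\epsilon/4}$ w.o.p. Given the arrows after time $0$, Lemma \ref{na}(i) and $P[M>\ell]\leq1/S$ bound the mean of $e^{|\cH|}$ by $\exp(2N_S/S)$. So $|\cH|\leq L^{\epsilon/2}$ w.o.p. We work on the intersection of these events.

The processes $\tilde M$ and $M$ agree off the paths that start from truncated sites. On those paths $\tilde M\geq5L-\zeta_0$, by induction over the events in time. Indeed, up to any given event, each absorbed mass is either the same in both processes or exceeds $\ell$ in both, so the two processes have the same $Y^\ell$. Consequently no evaporation is blocked on those paths, and the excess masses $(M_0(y)-5L)_+$ are carried along unchanged. This gives (G3). In the same way, a path that starts with mass at least $L$ never reaches mass zero, which gives (G2).

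For (G1) it now suffices to compare $M_S(0)$ with $\sum_{y\in\cH}M_0(y)$. The paths from $\cH$ form a tree with at most $2|\cH|$ segments. The mass falls by at most $\zeta_0$ along each segment, and masses add at the junctions. So $M_S(0)\geq\sum_{y\in\cH}M_0(y)-\zeta$.

For the other direction, let $M^\circ\leq M$ be the process in which all masses above $\ell$ are deleted at time $0$. Then $M_S(0)\leq\sum_{y\in\cH}M_0(y)+M^\circ_S(0)$. Trace a path back from $(0,S)$, choosing at each merger the branch that is heavier in $M^\circ$. Going forwards along this path, the mass in $M^\circ$ starts at no more than $\ell$. It at most doubles at each of the at most $n$ times when $\Delta_t>\ell$, and it grows by at most $\zeta_0$ between such times. Hence $M^\circ_S(0)\leq2^n(\ell+(n+1)\zeta_0)\leq\zeta$ for large $L$. \qed

\end{document}
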